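# Semisimplicity and the K-theoretic Gamma conjecture II for varieties with isolated torus fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety with a torus action having finitely many fixed points. We prove that its big quantum cohomology converges and is generically semisimple. We also prove the $K$-theoretic form of Gamma conjecture II for $X$: the Stokes basis of the quantum differential equation is the image of a $\mathbb Z$-basis of $K(X)$ under the $\widehat\Gamma$-framing. This basis comes from a full exceptional collection in the $\mathbb C^*$-equivariant derived category. The theorem covers all flag varieties $G/P$, all smooth projective toric and spherical varieties, and Hilbert schemes of points on toric surfaces. No Fano condition and no mirror are used.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety of dimension $n$ with convergent quantum cohomology. The $\widehat\Gamma$-framing [I09] assigns to a class $E$ in the topological $K$-group $K(X)$ the flat section
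$$\mathcal Z(E)=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1(X)}\big(\widehat\Gamma_X\cup(2\pi i)^{\deg/2}\operatorname{ch}E\big)$$
of the quantum connection.

Suppose that $\star_\tau$ is semisimple. Let $\Psi_1,\dots,\Psi_N$ be its normalized idempotents and $u_1,\dots,u_N$ the eigenvalues of multiplication by the Euler field. A phase $\theta\in\mathbb R$ is *admissible* if no nonzero difference $u_j-u_k$ lies in $\mathbb Re^{i\theta}$. There is then a unique basis of flat sections, the *Stokes basis*, with
$$e^{u_j/z}y_j\longrightarrow\Psi_j\qquad(z\to0,\ |\arg z-\theta|<\pi/2+\epsilon)\tag{1.1}$$
at all points near $\tau$ [GGI, Proposition 2.5.1].

Dubrovin's conjecture [Du], refined as Gamma conjecture II [GGI, CDG], predicts that $y_j=\mathcal Z(E_j)$ for a full exceptional collection $(E_j)$. Its $K$-theoretic or "topological" form [I23, Conjecture 2.7] predicts this for some classes $E_j\in K(X)$. These conjectures motivate Cotti's integral representations of solutions for Fano toric varieties, complete intersections and split projective bundles [C25].

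### Previous results

* Gamma conjecture II is known for projective spaces and Grassmannians [GGI, CDG], toric Fano manifolds [FZ], quadrics [HK], Hirzebruch surfaces [C22], del Pezzo surfaces [HKLSu] and Milnor hypersurfaces [HKLSo]. See also [Li] for a quadric projective bundle. For weak Fano toric varieties, the $K$-theoretic form goes back to [I09]. These proofs use explicit solutions, a mirror, or a computation of the quantum spectrum.
* Generic semisimplicity is known for toric varieties [I07] and was recently proved for $G/P$ [LLYZ]. It is inherited by projective bundles [IK].
* Convergence was recently proved for GKM manifolds, where both the fixed points and the one-dimensional orbits are isolated [Mi, I26]. Their semisimplicity is stated as an expectation in [I26, Remark 1.2(5)].

### The result

**Main Theorem.** *Let $T=\mathbb C^*$ act on $X$ with finitely many fixed points.*

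**(A)** *The big quantum product, equivariant or not, converges on a neighbourhood $B\subset H^*(X)$ of the large radius limit.*

**(B)** *The non-equivariant big quantum cohomology is generically semisimple.*

**(C)** *For every semisimple $\tau\in B$ and every admissible phase, there is a $\mathbb Z$-basis $E_1,\dots,E_N$ of $K(X)$ with $y_j=\mathcal Z(E_j)$. The Stokes matrix is the Gram matrix $\chi(E_j,E_k)$.*

**(D)** *The $E_j$ are the classes of equivariant complexes $\mathcal E_j$ which generate $D^b(X)$. The twists of the $\mathcal E_j$ by all characters of $T$, suitably ordered, form a full exceptional collection in $D^b([X/T])$.*

An action of a larger torus with finitely many fixed points reduces to this case by choosing a generic cocharacter. The theorem therefore applies to:

* all $G/P$, smooth Schubert varieties, Bott–Samelson varieties and algebraic GKM manifolds;
* all smooth projective toric or spherical varieties;
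* Hilbert schemes of points on smooth projective toric surfaces;
* projectivizations of sums of line bundles over any of these, including the bundles over toric bases in [C25].

The non-equivariant statements (A)–(C) are deformation invariant. They thus also hold for every rational surface and its Hilbert schemes of points.

We do not prove that the $\mathcal E_j$ form an exceptional collection after the action is forgotten. That is the remaining gap between (C), (D) and the categorical form of Gamma conjecture II.

### Method

For a fixed nonzero equivariant parameter $\lambda$, shift operators give a difference equation in $\nu=\lambda/z$. We show that its solutions attached to equivariant $K$-classes have no poles, which already implies (A). Compatibility of the difference equation with the quantum connection gives (B). Near the large radius limit, growth estimates identify its canonical solutions with explicit "window" objects. The canonical solutions change by mutations as the parameters move, and for small $\lambda$ they specialize to the Stokes basis.

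Several ideas are borrowed. Characterizing $K$-classes by weight bounds, and relating them to pole cancellation for difference equations, comes from the theory of stable envelopes [AO]. Equivariant Stokes bases for projective spaces and Grassmannians were computed in [TV, CV]. Deducing convergence from a residue recursion is the strategy of [Mi] in the GKM case. Canonical solutions of difference equations go back to Birkhoff [Bi].

## 2. Notation and standard facts

### Fixed points

Write $H_T^*(\mathrm{pt})=\mathbb C[\lambda]$ and $K_T(\mathrm{pt})=\mathbb Z[q^{\pm1}]$, with $\operatorname{ch}q=e^\lambda$. For $p\in X^T$, let $\mathrm{wt}(p)$ be the multiset of weights of $T_pX$, and put
$$\eta_p=\sum_{m\in \mathrm{wt}(p),\ m<0}|m|.$$
Fix a linearized ample line bundle with first Chern class $\omega$, and write $\omega|_p=w_p\lambda$. Number the fixed points $p_1,\dots,p_N$ so that $w_p$ is non-increasing.

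Let $C_p^+$ and $C_p^-$ be the attracting and repelling Białynicki-Birula cells. Each $X_j=C^+_{p_1}\cup\dots\cup C^+_{p_j}$ is open, and $C^+_{p_j}$ is closed in $X_j$. Let $O_p^\pm$ be the class of the structure sheaf of the closure of $C_p^\pm$. Each of these two families is a basis of $K_T(X)$, and
$$O_p^\pm|_p=\prod_{m\in\mathrm{wt}(p),\ \pm m<0}(1-q^{-m}),\qquad O_p^\pm|_{p'}=0\ \text{ unless }p'=p\text{ or }\pm(w_p-w_{p'})>0.\tag{2.1}$$
The equivariant Euler form is
$$\chi_T(E,F)=\sum_p\frac{E|_p(q^{-1})\,F|_p(q)}{\prod_{m\in\mathrm{wt}(p)}(1-q^{-m})}\in\mathbb Z[q^{\pm1}].$$
It is unimodular, because $\chi_T((O^-_{p'})^\vee,O^+_p)$ is unitriangular by (2.1). Its constant term $\langle E,F\rangle$ is the Euler form of $D^b([X/T])$. Put $V=K_T(X)\otimes\mathbb C$.

### Quantum cohomology

Choose a homogeneous $\mathbb C[\lambda]$-basis $\phi_1=1,\phi_2,\dots,\phi_N$ of $H_T^*(X)$. Derivatives and holomorphy always refer to this frame. For $\lambda\neq0$ we also use the basis of idempotents $1_p$, defined by $1_p|_{p'}=\delta_{pp'}$. A family indexed by $X^T$, such as $w$, is regarded as a diagonal operator in this basis. The equivariant Poincaré pairing is $(\ ,\ )$.

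Write $\tau=\sum\tau^\alpha\phi_\alpha$, and give the curve class $d$ the Novikov weight $Q^{\omega\cdot d}$. Let $\star$ be the equivariant big quantum product, and set
$$\mu\phi_\alpha=\tfrac12(\deg\phi_\alpha-n)\phi_\alpha,\qquad U=\Big(c_1^T(X)+\sum_\alpha(1-\tfrac12\deg\phi_\alpha)\tau^\alpha\phi_\alpha\Big)\star.$$
The fundamental solution is defined by
$$(\alpha,L\beta)=(\alpha,\beta)+\sum_{(k,d)\ne(0,0)}\frac{Q^{\omega\cdot d}}{k!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\beta}{-z-\psi}\Big\rangle^T_{0,k+2,d}.$$
It satisfies the following identities [Gi96, CIJ]:
$$z\partial_\alpha L=-\phi_\alpha\star L,\quad zQ\partial_QL=L\omega-\omega\star L,\quad L|_{Q=0}=e^{-\tau/z},\quad L(-z)^*L(z)=1.\tag{2.2}$$
Write $\omega\star=\omega+\sum_{k\ge1}\Omega_kQ^k$ and $\bar L=Le^{\tau/z}=\sum_l\bar L_lQ^l$. Then $\bar L_0=1$ and
$$(zl+\operatorname{ad}\omega)\bar L_l=-\sum_{k=1}^l\Omega_k\bar L_{l-k}.\tag{2.3}$$
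Put $\nu=\lambda/z$. By (2.3), the coefficients of $L$ as a series in $(Q,\tau)$ are rational in $(\lambda,z)$. For $z\neq0$ their poles lie in a discrete set of nonzero rational values of $\nu$.

### The equivariant framing

For $E\in V$ put
$$g(E)=\sum_p\gamma_p\,E|_p(e^{2\pi i\nu})\,1_p,\qquad \gamma_p=\Big(\frac z{2\pi}\Big)^{n/2}\prod_{m\in\mathrm{wt}(p)}z^{m\nu}\,\Gamma(1+m\nu).$$
This is the equivariant version of $(2\pi)^{-n/2}z^{-\mu}z^{c_1}\widehat\Gamma_X(2\pi i)^{\deg/2}\operatorname{ch}E$; compare [CIJ]. It depends on a choice of $\log z$. We identify $q$ with $e^{2\pi i\nu}$. For $r\in\mathbb Q$ put
$$\Delta_{r,p}=\prod_{m\in\mathrm{wt}(p)}\frac{\prod_{c\le\lfloor rm\rfloor}(m\lambda+cz)}{\prod_{c\le0}(m\lambda+cz)}=\prod_{m\in\mathrm{wt}(p)}z^{\lfloor rm\rfloor}\frac{\Gamma(1+m\nu+\lfloor rm\rfloor)}{\Gamma(1+m\nu)}.$$

We use the following theorem of Iritani [I17, Theorem 3.14], which extends [BMO] to big quantum cohomology. We apply it to the two generators of the cocharacter lattice.

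**Shift operator theorem.** *Let*
$$S=L(\lambda,z)\circ Q^{w-w_{\min}}\Delta_1^{-1}\circ L(\lambda+z,z)^{-1},\tag{2.4}$$
*where the middle factor is diagonal in the bases $(1_p)$ at $\lambda+z$ and at $\lambda$. In the frame $(\phi_\alpha)$, the entries of $S$ and of $Q^{w_{\max}-w_{\min}}S^{-1}$ lie in $\mathbb C[\lambda,z][[Q,\tau]]$.*

## 3. Cancellation of poles

**Proposition 3.1.** *Let $\nu_0\in\mathbb Q$ and $E\in V$. Expand $L\,Q^{-\nu_0w}g(E)$ in $\tau$ and in fractional powers of $Q$. Every coefficient is holomorphic along $\nu=\nu_0$, $z\ne0$.*

*Proof.* Write $-\nu_0=r=a/b$ in lowest terms, with $b\ge1$, and put $\lambda'=\lambda+rz$. Let $X'$ be the fixed locus of $\mu_b\subset T$. It is smooth and projective, and has the same $T$-fixed points as $X$. We denote the equivariant parameter of $H_T^*(X')$ by $\lambda'$.

*Step 1: reduction to cohomology classes on $X'$.* Let $f_m$ be the fractional part of $rm$. Then
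$$\Delta_{r,p}\,g(E)|_p=\Big(\frac z{2\pi}\Big)^{n/2}\prod_{m\in\mathrm{wt}(p)}z^{m\lambda'/z-f_m}\,\Gamma\Big(1-f_m+\frac{m\lambda'}z\Big)\cdot E|_p\big(e^{2\pi i\nu_0}e^{2\pi i\lambda'/z}\big).$$
The numbers $f_m$ and $e^{2\pi im\nu_0}$ depend only on $m \bmod b$. So the right side is the restriction to $p$ of a characteristic class of the $\mu_b$-eigencomponents of $TX|_{X'}$ and $E|_{X'}$.

Expand this class in a $\mathbb C[\lambda']$-basis of the free module $H_T^*(X')$. The coefficients are formal power series in $\lambda'$. They are also meromorphic at $\lambda'=0$, by localization, and hence holomorphic there.

This proves the case $\nu_0=0$, where $L$ has no pole. For $\nu_0\ne0$ it remains to show that the coefficients of
$$\sum_p(\alpha,L1_p)\,Q^{rw_p}\,\Delta_{r,p}^{-1}\,\beta|_p\qquad\big(\alpha\in H_T^*(X),\ \beta\in H^*_T(X')\big)\tag{3.1}$$
are regular at $\lambda'=0$. We use an orbifold variant of the construction of shift operators.

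*Step 2: a proper moduli space.* Let
$$\mathcal X=\big[(X\times(\mathbb C^2\setminus0))/\mathbb C^*\big],\qquad s\cdot(x,y_0,y_1)=(s^ax,\,sy_0,\,s^by_1).$$
This is an $X$-bundle over $C=\mathbb P(1,b)$. The point $0=\{y_1=0\}$ of $C$ has trivial isotropy, and $\infty=\{y_0=0\}$ has isotropy $\mu_b$.

Let $\widehat T=T\times\mathbb C^*$ act, the second factor scaling $y_1$ so that $T_0C$ has weight $-z$. It acts on the fibre over $0$ through $\lambda$, and on the fibre over $\infty$ through $\lambda'$. Let $T'\subset\widehat T$ be the subtorus with Lie algebra $\lambda'=0$. It acts nontrivially on $C$. After passing to a finite cover, it acts trivially on the fibre over $\infty$.

Consider genus zero twisted stable maps to $\mathcal X$ [AGV] of degree one over $C$, and of fixed degree for the line bundle induced by $\omega$. Take $k+1$ ordinary markings and a last marking with isotropy $\mu_b$. The moduli stack is proper. Each map consists of a section and some trees in fibres.

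Inside the $T'$-fixed locus, let $F$ be the substack on which the preimage of $\infty$ consists of the last marking alone. It is open. It is also closed. Indeed, $T'$ acts trivially on a tree over $\infty$, so it acts with nonzero weight on the smoothing parameter of the node joining that tree to the section. Such a node cannot be smoothed in a $T'$-fixed family. Thus $F$ is proper.

On $F$, all trees and ordinary markings lie over $0$, and the last marking evaluates to $X'$. For homogeneous classes $\alpha_0,\dots,\alpha_k,\beta$, consider the $\widehat T$-equivariant integral
$$I=\int_{[F]^{\rm vir}}\frac{\prod_{l=0}^k\mathrm{ev}_l^*\alpha_l\cdot\mathrm{ev}_\infty^*\beta}{e(N_F^{\rm vir})}.$$
The torus $T'$ acts trivially on $F$ and with nonzero weights on $N_F^{\rm vir}$. Expanding in $z^{-1}$ and using properness gives $I\in\mathbb C[\lambda']((z^{-1}))$. Since $I$ is homogeneous, it is a power of $z$ times a power series in $\lambda'/z$.

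*Step 3: localization.* We compute $I$ by virtual localization for $\widehat T$ [GP]. A fixed map is the constant section $\sigma_p$, glued at $0$ to a $T$-fixed map in $\overline M_{0,k+2}(X,d)$ whose last marking goes to $p$. There is no tree when $(k,d)=(0,0)$. The degree of the whole map is $rw_p+\omega\cdot d$.

The normal bundle of $\sigma_p$ is $\bigoplus_m\mathcal O(am)$. In the summand of weight $m$, the monomial $y_0^{am-bc}y_1^c$ has weight $m\lambda+cz$. It contributes to $H^0$ for $0\le c\le\lfloor rm\rfloor$ and to $H^1$ for $\lfloor rm\rfloor<c<0$. Hence
$$e\big(H^0(N_{\sigma_p})-H^1(N_{\sigma_p})-T_pX\big)=\Delta_{r,p}.$$
By the normalization sequence, the Euler class of the virtual normal bundle is that of the tree in $\overline M_{0,k+2}(X,d)$, multiplied by three factors:

* the factor $\Delta_{r,p}$;
* the factor $-z-\psi$ from smoothing the node;
* the Euler class of $H^0(C,TC)-H^0(C,TC(-0-\infty))$, a nonzero monomial in $z$ independent of $p,d,k$.

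Apart from this last factor, the case without a tree contributes $(\alpha_0,1_p)\Delta_{r,p}^{-1}\beta|_p$.

Take $\alpha_0=\alpha$ and $\alpha_1=\dots=\alpha_k=\tau$. Up to a nonzero constant times a power of $z$, the sum of the contributions is the part of (3.1) of order $k$ in $\tau$ and of the given degree in $Q$. By Step 2, this rational function is regular at $\lambda'=0$. ∎

## 4. Convergence

Put $\Lambda=\mathbb C[[Q,\tau]]$. The next lemma is Givental's factorization [Gi98].

**Lemma 4.1.** *Set $\lambda=1$. There are $u_p\in\tau|_p+Q\Lambda$ such that the coefficients of $R=Le^{\nu u}$ are rational functions of $\nu$ bounded at infinity, and $R\equiv1\bmod Q$.*

*Proof.* The connection
$$d+z^{-1}\Big(\sum_\alpha\phi_\alpha\star\,d\tau^\alpha+\omega\star\,\frac{dQ}Q\Big)$$
is flat, and is diagonal modulo $Q$. By Hensel's lemma the quantum algebra splits over $\Lambda$.

Choose a constant class $v$ whose restrictions $v|_p$ are distinct. The usual recursion in powers of $z$ gives a gauge transformation $P\in GL_N(\Lambda[[z]])$, with $P\equiv1\bmod Q$, which diagonalizes the covariant derivative along $v$. The other components then become diagonal too. Indeed, by flatness their lowest off-diagonal term in $z$ would commute with $v\star$.

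The diagonal entries are closed forms congruent to $z^{-1}(d\tau|_p+w_p\,dQ/Q)$ modulo $Q$. They can therefore be written as
$$z^{-1}(du_p+w_p\,dQ/Q)+df_p,\qquad u_p\in\tau|_p+Q\Lambda,\quad f_p\in Q\Lambda[[z]].$$
Now $Pe^{-f}e^{-u/z}$ satisfies the second and third identities of (2.2), which determine $L$. So $R=Pe^{-f}$ is regular at $z=0$. Its coefficients are rational because those of $L$ are. ∎

Write $\tau=\tau_0+\tau_2+\tau'$ for the components of degree $0$, $2$ and $>2$.

**Proposition 4.2.** *For some $\epsilon>0$, the quantum product converges for $|\lambda|<4$ on the connected domain*
$$\mathcal D=\big\{(Q,\tau):\ \|\tau'\|<\epsilon,\ \ |Q|^{\omega\cdot d}|e^{\tau_2\cdot d}|<\epsilon^{\omega\cdot d}\ \text{ for }d\in\overline{NE}(X)\setminus0\big\}.$$

*Proof.* First set $\lambda=1$. Let $M$ be the least common multiple of all the tangent weights. At rational points outside $\frac1M\mathbb Z$, the vectors $g(O_p^+)$ form a holomorphic frame. By Proposition 3.1, the poles of the coefficients of $L$ therefore lie in $\Sigma=\frac1M\mathbb Z\setminus0$.

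Let $\nu_0\in\Sigma$, and let $\pm$ be its sign. By (2.1), the function $\gamma_p\,O_p^\pm|_p$ is holomorphic and nonzero at $\nu_0$, since the zeros of the second factor cancel exactly the poles of the first. Apply Proposition 3.1 to $O_p^\pm$ and divide by this function. It follows that $R(1+K_{\nu_0})$ is holomorphic at $\nu_0$, where $K_{\nu_0}$ has zero diagonal and
$$(K_{\nu_0})_{p'p}=Q^{\nu_0(w_p-w_{p'})}\,e^{\nu(u_p-u_{p'})}\,\frac{\gamma_{p'}\,O^\pm_p|_{p'}}{\gamma_p\,O_p^\pm|_p}\qquad(p'\neq p).$$
By (2.1), each exponent of $Q$ that occurs is at least $|\nu_0|$.

Consider the annulus $\frac1{4M}<|\nu-\nu_0|<\frac1{2M}$. There, Stirling's formula and the reflection formula bound $\nu^{-m\nu}\Gamma(1+m\nu)$ and its inverse by $C^{1+|\nu_0|}$. Hence
$$\|K_{\nu_0}\|\le C^{1+|\nu_0|}|Q|^{|\nu_0|}\qquad(|Q|\le1,\ \|u\|\le1),\tag{4.1}$$
with $C$ independent of $\nu_0$.

Let $\mathscr B$ be the Banach space of bounded holomorphic matrix functions on the complement of the closed discs of radius $\frac1{4M}$ about the points of $\Sigma$. Let $[\ \cdot\ ]_{\nu_0}$ denote the negative part of the Laurent expansion on the annulus about $\nu_0$. This operation maps bounded holomorphic functions on the annulus to $\mathscr B$, with norm bounded independently of $\nu_0$. By (4.1),
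$$\mathcal Kf=\sum_{\nu_0\in\Sigma}[fK_{\nu_0}]_{\nu_0}$$
is a bounded operator on $\mathscr B$. It is holomorphic in $(Q^{1/M},u)$ near the origin and vanishes at $Q=0$.

Regard $\widetilde R=R(\infty)^{-1}R$ as a formal series in $(Q,u)$. Each coefficient of $\widetilde R-1$ is a rational function vanishing at infinity, so it is the sum of its principal parts. Therefore $(1+\mathcal K)\widetilde R=1$. This equation has a unique formal solution with coefficients in $\mathscr B$, and the Neumann series shows that it converges.

Since $L=1$ at $\nu=0$, we have $L=\widetilde R(0)^{-1}\widetilde R(\nu)e^{-\nu u}$. Thus $L_1=-\partial_\nu L|_{\nu=0}$ converges as a series in $(Q,u)$. The string equation gives $L_1(1)=\tau$, so the invertible change of variables $(Q,u)\mapsto(Q,\tau)$ converges. Finally $\phi_\alpha\star=\partial_\alpha L_1$. The product therefore converges near $(Q,\tau)=0$ when $\lambda=1$.

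By the divisor equation, the coefficient of $Q^l(\tau')^J$ in a structure constant has the form $\sum_{\omega\cdot d=l}c_{d,J}e^{\tau_2\cdot d}$. This is a Laurent polynomial of degree $O(l)$ in $e^{\tau_2}$, bounded by $C^{1+l+|J|}$ on a fixed neighbourhood of $\tau_2=0$. Cauchy's inequalities and the binomial theorem give a bound of the same form for each $c_{d,J}$. For general $\lambda$, the coefficient $c_{d,J}$ is a monomial in $\lambda$ of degree $O(1+l+|J|)$. The proposition follows. ∎

This proves (A), with the convex domain $B=\{\tau:(1,\tau)\in\mathcal D\}$. From now on $Q=1$ and $\tau\in B$. Put
$$Y_E(\tau,\lambda,z)=L\,g(E),$$
and let $Y$ be the matrix with columns $Y_{O_p^+}$.

**Corollary 4.3.** *The functions $Y_E$ are holomorphic for $\tau\in B$, $|\lambda|<4$ and $\log z\in\mathbb C$, and $Y_E|_{\lambda=0}=\mathcal Z(E)$. The matrix $Y$ is everywhere invertible, and*
$$z\partial_\alpha Y=-\phi_\alpha\star Y,\qquad(z\partial_z+\lambda\partial_\lambda)Y=(z^{-1}U-\mu)Y,\tag{4.2}$$
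$$\big(Y_E(\tau,\lambda,e^{-\pi i}z),\,Y_F(\tau,\lambda,z)\big)=\chi_T(E,F),\tag{4.3}$$
$$Y(\tau,\lambda,z)=S(\tau,\lambda,z)\,Y(\tau,\lambda+z,z).\tag{4.4}$$
*Here $S^{\pm1}$ are holomorphic for $|\lambda|<2$ and $|z|<\sqrt2$, including at $z=0$.*

*Proof.* The series $\bar L$ solves an equation in $Q$ with a regular singularity at $0$. Hence $L$ converges on $\mathcal D$ and is meromorphic in $(\lambda,z)$ for $z\ne0$, with the poles described after (2.3). The polar coefficients of $LQ^{-\nu_0w}g(E)$ at $\nu_0$ vanish as formal series, by Proposition 3.1. So they vanish identically, and in particular at $Q=1$.

The expression (2.4) is holomorphic on $\mathcal D$ times a neighbourhood of the torus $|\lambda|=2$, $|z|=\sqrt2$, on which $\nu\notin\mathbb Q$. By the shift operator theorem, its Laurent expansion in $(\lambda,z)$ has no negative powers. Thus $S$ extends to the polydisc. The same argument applies to $S^{-1}$.

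Equation (4.4) follows from $\gamma_p(\lambda+z,z)=\Delta_{1,p}\gamma_p(\lambda,z)$. The equations (4.2) follow from (2.2) and the degree and divisor axioms.

For (4.3), use the last identity of (2.2) and localization. Each tangent weight contributes
$$\frac{-iz}{2\pi}\cdot\frac{e^{\pi im\nu}\,\Gamma(1-m\nu)\Gamma(1+m\nu)}{m\lambda}=\frac1{1-q^{-m}}.$$
Invertibility of $Y$ follows from (4.3) and the unimodularity of $\chi_T$. ∎

We also need a growth bound. Let $\lambda\neq0$, and use the Hilbert–Schmidt norm in the basis $(1_p)$. For real $c$ we have $|l+c\nu|\ge l\,|\sin\arg\nu|$. The method of majorants applied to (2.3), together with $\bar L(z)^{-1}=\bar L(-z)^*$, gives
$$\|\bar L^{\pm1}\|\le C\exp\frac{\varrho\,|\nu|}{|\sin\arg\nu|},\qquad\varrho=\varrho(\tau,\lambda)=\frac1{|\lambda|}\sum_{k\ge1}\frac{\|\Omega_k\|}k.\tag{4.5}$$
Combine this with Stirling's formula and (2.1). On every closed sector containing no real direction we get, locally uniformly in $(\tau,\lambda)$,
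$$\|Y(\tau,\lambda,\lambda/\nu)^{\pm1}\|\le Ce^{C|\nu|}\qquad(|\nu|\ge1).\tag{4.6}$$

## 5. The difference equation and semisimplicity

Let $\mathcal P$ be the connected manifold of points $x=(\tau,\log\lambda)$ with $\tau\in B$ and $0<|\lambda|<2$. For $x\in\mathcal P$ write $Y(\nu)=Y(\tau,\lambda,\lambda/\nu)$, where $|\arg\nu|<\pi$ and $\log z=\log\lambda-\log\nu$. At fixed $\nu$, the equations (4.2) read
$$d_xY=-(\nu\Theta+\Theta')Y,\qquad\Theta=\sum_\alpha\phi_\alpha\star\frac{d\tau^\alpha}\lambda-U\frac{d\lambda}{\lambda^2},\qquad\Theta'=\mu\frac{d\lambda}\lambda.\tag{5.1}$$
Put $S_0=S|_{z=0}$.

**Lemma 5.1.** *For large $|\nu|$ we have $Y(\nu+1)=A(\nu)Y(\nu)$, where $A=A_0+A_1\nu^{-1}+\cdots$ is holomorphic in $(x,\nu^{-1})$ near $\nu^{-1}=0$. Moreover:*

1. *$A_0=e^{-U/\lambda}S_0^{-1}$ and $A_1^*=-A_1$.*
2. *$A_0$ and $S_0$ are operators of quantum multiplication.*
3. *Where $\star$ is semisimple, let $e^{-a_j}$ be the eigenvalue of $A_0$ on the $j$-th idempotent. Then $da_j$ is the corresponding eigenvalue of $\Theta$.*

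*Proof.* By (4.4), $S^{-1}$ carries $Y(\tau,\lambda,z)$ to $Y(\tau,\lambda+z,z)$. Put $c=\log(1+1/\nu)$. The path
$$(\lambda_s,z_s)=e^{-sc}(\lambda+z,z),\qquad 0\le s\le1,$$
ends at $(\lambda,\lambda/(\nu+1))$. Along it, (4.2) gives
$$\partial_sY=-c\,\big(z_s^{-1}U(\lambda_s)-\mu\big)Y.$$
The coefficient is holomorphic at $\nu^{-1}=0$, where it equals $-U/\lambda$. This gives $A$ and the formula for $A_0$.

For $\operatorname{Im}\nu<0$, the pairing $(Y_E(-\nu),Y_F(\nu))$ is $1$-periodic by (4.3). Hence $A(-\nu-1)^*=A(\nu)$, and so $A_1^*=-A_1$.

Compatibility with (5.1) gives $dA=-\Theta A+\nu[A,\Theta]+[A,\Theta']$. The term of order $\nu$ says that $A_0$ commutes with every $\phi_\alpha\star$. Thus $A_0=(A_01)\star$, and (2) follows. The term of order $\nu^0$ is
$$dA_0=-\Theta A_0+[A_1,\Theta]+[A_0,\Theta'].$$
Its diagonal part in the frame of idempotents is (3). ∎

**Proof of (B).** For each $\lambda\neq0$, the product tends to the semisimple equivariant cup product in the large radius limit. So the semisimple locus is dense in $B$ for each such $\lambda$.

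Fix $\tau_*\in B$. Near $(\tau_*,0)$ the operator $S_0$ is invertible, and by continuity it is a quantum multiplication also at $\lambda=0$. Holomorphic functional calculus gives a holomorphic class $\ell=\sum\ell^\alpha(\tau,\lambda)\phi_\alpha$ with $S_0=\exp(\ell\star)$.

On the semisimple locus, denote by a subscript $j$ the eigenvalue on the $j$-th idempotent. Put
$$u_j=U_j+\lambda\ell_j.$$
For $\lambda\ne0$ we may take $a_j=u_j/\lambda$. Then Lemma 5.1(3) becomes
$$du_j=\sum_\alpha(\phi_\alpha)_j\,d\tau^\alpha+\ell_j\,d\lambda.\tag{5.2}$$
By continuity this also holds at semisimple points with $\lambda=0$.

Equation (5.2) has two consequences. First, the matrix $((\phi_\alpha)_j)$ is invertible, so the $u_j$ are local coordinates at fixed $\lambda$. Second, every $u_j$ is annihilated by the vector field
$$\xi=\partial_\lambda-\sum_\alpha\ell^\alpha\partial_\alpha .$$

Let $\mathfrak d$ be the discriminant of the characteristic polynomial of $U+\lambda\,\ell\star$. Both $\mathfrak d$ and $\xi$ are holomorphic on a full neighbourhood of $(\tau_*,0)$. We have shown that $\mathfrak d\not\equiv0$ and $\xi\mathfrak d=0$. Since $\xi$ is transverse to $\lambda=0$, the function $\mathfrak d$ cannot vanish identically on $\lambda=0$. Thus $U|_{\lambda=0}$ has distinct eigenvalues for generic $\tau$. ∎

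## 6. Canonical classes and their mutations

Call $x\in\mathcal P$ *regular* if $A_0(x)$ has distinct eigenvalues. The product is then semisimple. Since the $a_j$ are local coordinates at fixed $\lambda$, the regular points form the complement of a proper analytic subset. This complement is connected.

For regular $x$ put
$$\mathcal A(x)=\{a\in\mathbb C:\ e^{-a}\text{ is an eigenvalue of }A_0(x)\}.$$
This is a union of $N$ cosets of $2\pi i\mathbb Z$. Let $\Psi_a$ be a normalized idempotent for the eigenvalue $e^{-a}$, chosen to depend only on the coset of $a$.

For $|\theta|<\pi/2$, the *height* of $a$ is $\operatorname{Im}(ae^{-i\theta})$. Call $(x,\theta)$ *generic* if $x$ is regular and all heights are distinct. The real parts of the elements of $\mathcal A(x)$ are bounded. It follows that genericity is an open condition and that the order by height is locally constant. It also follows that, for fixed regular $x$, the non-generic $\theta$ are isolated.

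**Proposition 6.1.** *For generic $(x,\theta)$ there are $\delta>0$ and a $\mathbb C$-basis $(e_a)_{a\in\mathcal A(x)}$ of $V$, with $e_{a-2\pi i}=qe_a$, having the following properties.*

1. *$Y_{e_a}(\nu)=e^{-a\nu}(\Psi_a+O(\nu^{-1}))$ on the sector $|\arg\nu+\theta|\le\pi/2+\delta$.*
2. *Let $E=\sum c_be_b$. Suppose that $Y_E=O(e^{-a\nu})$ on a non-real ray $\arg\nu=\beta$ in that sector. Then $\operatorname{Re}((b-a)e^{i\beta})\ge0$ whenever $c_b\ne0$. In particular, if the bound holds on both rays $\arg\nu=-\theta\pm\pi/2$, then $E\in\mathbb Ce_a$.*
3. *$\langle e_a,e_a\rangle=1$, and $\langle e_a,e_b\rangle=0$ if $a$ is lower than $b$.*
4. *The classes $e_a$ are locally constant in $(x,\theta)$.*

*Proof. Construction of solutions.* Let $\Psi$ be the frame of normalized idempotents, and put $D=\Psi^{-1}A_0\Psi$. The matrix $\Psi^{-1}A_1\Psi$ is skew-symmetric, so it has zero diagonal. As $D$ has distinct entries, a gauge transformation $\Psi(1+P/\nu)$ brings the difference equation to the form
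$$Z(\nu+1)=\Big(D+\sum_{k\ge2}G_k\nu^{-k}\Big)Z(\nu).$$
The Borel transform $\widehat G(\zeta)=\sum_{k\geq 2} G_k\zeta^{k-1}/(k-1)!$ is entire, and $\|\widehat G(\zeta)\|\le C|\zeta|e^{C|\zeta|}$.

Let $\mathbf v$ be the coordinate vector of $\Psi_a$. We seek a solution
$$Z=e^{-a\nu}\Big(\mathbf v+\int_0^{\infty e^{i\theta}}e^{-\nu\zeta}f(\zeta)\,d\zeta\Big).$$
It suffices to solve the Volterra equation
$$(e^{-a-\zeta}-D)f(\zeta)=\widehat G(\zeta)\mathbf v+\int_0^\zeta\widehat G(\zeta-\zeta')f(\zeta')\,d\zeta'.$$
By genericity, $\|(e^{-a-\zeta}-D)^{-1}\|\le C(1+|\zeta|^{-1})$ on a thin sector about $\arg\zeta=\theta$. After multiplication by this inverse, the inhomogeneous term is bounded by $Ce^{C|\zeta|}$. The kernel is bounded by $Ce^{C|\zeta-\zeta'|}$, since $|\zeta-\zeta'|\le|\zeta|$.

Picard iteration gives a holomorphic solution on the thin sector, with $\|f\|\le C'e^{C'|\zeta|}$. Rotating the ray of integration gives a solution $y_a$ of the difference equation with the asymptotics in (1). The construction is holomorphic and locally uniform in $x$, and the same $y_a$ serves for nearby $\theta$.

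*The classes.* The vector $Y^{-1}y_a$ is holomorphic and $1$-periodic on a half-plane $\operatorname{Re}(\nu e^{i\theta})\gg0$. It is therefore a holomorphic function of $q\in\mathbb C^*$. Apply (4.6) on two half-strips of width one, along the rays $\arg\nu=\pm\beta$ for a small $\beta>0$. This shows that the function has polynomial growth at $q=0$ and $q=\infty$. It is thus a Laurent polynomial, and $y_a=Y_{e_a}$ for some $e_a\in V$.

Choose one $a$ in each coset. The corresponding $N$ solutions are linearly independent for large $\nu$ in the half-plane. So the determinant of their coefficient matrix has no zeros on $\mathbb C^*$, and is a unit of $\mathbb C[q^{\pm1}]$. Hence $(e_a)$ is a basis.

*Proof of (2).* Write $E=\sum_jf_j(q)e_{a_j}$, with one $a_j$ in each coset. The $\Psi_{a_j}$ are linearly independent, so each $f_j(q)e^{-a_j\nu}$ is $O(e^{-a\nu})$ on the ray. Distinct powers of $q$ have distinct exponential rates on a non-real ray. The bound therefore holds for each monomial, which is the first assertion. On the two boundary rays it forces $b$ and $a$ to have the same height.

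*Proof of (3).* On the ray $\arg\nu=-\theta-\pi/2$ we have $|q|\to\infty$. There (4.3) gives
$$\chi_T(e_a,e_b)=e^{(a-b)\nu}\big((\Psi_a,\Psi_b)+O(\nu^{-1})\big).$$
This Laurent polynomial tends to $0$ if $a$ is lower than $b$, and to $1$ if $a=b$. Its constant term equals the limit.

*Proof of (4).* Locally, $e_a$ is a holomorphic function of $x$ with values in a finite-dimensional subspace of $V$, because the estimates are uniform. By (5.1) and Lemma 5.1(3),
$$Y_{de_a}=(d+\nu\Theta+\Theta')y_a=e^{-a\nu}\big(\nu(\Theta-da)\Psi_a+O(1)\big)=O(e^{-a\nu}).$$
By (2), $de_a$ is a scalar $1$-form times $e_a$. Differentiating $\langle e_a,e_a\rangle=1$ shows that this form vanishes. ∎

Call a generic pair $(x,\theta)$ *good* if there are objects $\mathcal E_a\in D^b([X/T])$ such that:

* $[\mathcal E_a]=e_a$ and $\mathcal E_{a-2\pi i}=q\otimes\mathcal E_a$;
* ordered by decreasing height, they form a full exceptional collection.

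The signs of the $\Psi_a$ do not matter here, because objects can be shifted.

**Proposition 6.2.** *If one generic pair is good, then all are.*

*Proof.* Goodness is locally constant by Proposition 6.1(4), and the regular locus is connected. So it suffices to fix $x$ and cross one non-generic phase $\theta_0$. Let $e_a^-$ and $e_a^+$ be the classes for phases just below and just above $\theta_0$.

Divide $\mathcal A(x)$ into *blocks* of equal height at $\theta_0$. Each block has at most $N$ elements, and there are finitely many blocks modulo $2\pi i$. Crossing $\theta_0$ preserves the order of the blocks and reverses the order within each block.

Both families have the asymptotics of Proposition 6.1(1) on every ray with $|\arg\nu+\theta_0|<\pi/2$. Apply part (2) of that proposition on the non-real rays among these, and compare leading terms. We obtain
$$e_a^+\in e_a^-+V_a,\qquad V_a=\operatorname{span}\{e_b^-:\ b-a\in\mathbb R_{>0}e^{i\theta_0}\}.$$
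By triangularity, $V_a$ is also spanned by the corresponding classes $e_b^+$.

These indices $b$ precede $a$ in its block before the crossing, and follow it afterwards. By part (3), $\langle V_a,e_a^+\rangle=0$, and the form is nondegenerate on $V_a$. These conditions determine $e_a^+$. It is the left mutation of $e_a^-$ through all its predecessors in the block.

Thus the crossing replaces each block by its left dual, and the opposite crossing is given by right mutations. Perform the same mutations on objects. They preserve fullness and exceptionality, and they commute with tensoring by $q$. ∎

## 7. A good pair near the large radius limit

By the *weights* of an equivariant complex at $p$ we mean the weights of its derived fibre. We use Halpern-Leistner's theorem [HL, Theorems 2.10 and 3.29] for the stratification by attracting cells; see also [BFK].

**Window theorem.** *Fix $0\le j\le N$, with $X_0=\emptyset$, and fix integers $v_p$ for the fixed points $p\notin X_j$.*

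1. *Every object of $D^b([X_j/T])$ extends to an object of $D^b([X/T])$ whose weights at each $p\notin X_j$ lie in $[v_p,v_p+\eta_p)$.*
2. *Suppose that at each $p\notin X_j$ the weights of $\mathcal F$ are $\ge v_p$ and those of $\mathcal G$ are $<v_p+\eta_p$. Then restriction to $X_j$ induces an isomorphism on $\operatorname{RHom}(\mathcal F,\mathcal G)^T$.*

Let $\kappa_p$ be real numbers that are distinct modulo $\mathbb Z$, and put $\mathcal H=\bigcup_p(\kappa_p+\mathbb Z)$. For $h\in\mathbb R$ put
$$I_p(h)=\mathbb Z\cap[\kappa_p-h,\ \kappa_p-h+\eta_p].$$
This set has $\eta_p+1$ elements if $h\in\kappa_p+\mathbb Z$, and $\eta_p$ elements otherwise. Let $V(h)\subset V$ be the space of classes whose restriction to each $p$ involves only powers $q^k$ with $k\in I_p(h)$.

**Lemma 7.1.** *There is a full exceptional collection $(W_h)_{h\in\mathcal H}$ in $D^b([X/T])$, ordered by decreasing $h$, with $W_{h-1}=q\otimes W_h$. Its objects generate $D^b(X)$. Moreover $V(h)=\mathbb C[W_h]$ for $h\in\mathcal H$, and $V(h)=0$ otherwise.*

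*Proof.* Let $h=\kappa_{p_j}-k$ with $k\in\mathbb Z$, and write $C=C^+_{p_j}$. The sheaf $q^k\otimes\mathcal O_C$ on $X_j$ vanishes at $p_l$ for $l<j$. By the Koszul resolution, its weights at $p_j$ lie in $I_{p_j}(h)$. Part 1 of the window theorem extends it to an object $W_h$ with weights in $I_p(h)$ at every $p$. We choose the extensions compatibly with tensoring by $q$.

By part 2, the equivariant endomorphisms of $W_h$ can be computed on $X_j$. They are given by $\Gamma(C,\wedge^\bullet N_C)^T$. This space is $\mathbb C$, because the linear functions on $C$ and the normal directions all have negative weights.

If $h<h'$, apply part 2 with $j=0$ and $v_p=\lceil\kappa_p-h\rceil$. It gives $\operatorname{RHom}(W_h,W_{h'})^T=0$.

The sheaves $q^k\otimes\mathcal O_C$ generate the complexes on $X_j$ supported on the affine space $C$, with or without equivariance. Their extensions are supported on $X\setminus X_{j-1}$. Descending induction on $j$ proves both generation statements.

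Finally, let $0\ne E\in V(h)$, and let $p$ be the first fixed point with $E|_p\neq0$. By (2.1), $E|_p$ is divisible by $O_p^+|_p$, a polynomial of degree $\eta_p$ with nonzero constant term. Hence $I_p(h)$ has $\eta_p+1$ elements. This forces $h\in\mathcal H$, determines $p$, and determines $E|_p$ up to a scalar. It follows that $\dim V(h)\le1$. ∎

**Proposition 7.2.** *Every generic pair is good.*

*Proof.* By Proposition 6.2 it suffices to find one good pair. Take $\log\lambda=0$ and $\theta=0$. At $\lambda=1$ the numbers $\tau|_p$ are linear coordinates on $B$. Put
$$\kappa_p=\frac{\operatorname{Im}\tau|_p}{2\pi}-\frac{\eta_p}2.$$
Choose a relatively compact open subset of $B$ and $\epsilon>0$ such that, on this subset, all gaps in $\mathcal H$ exceed $2\epsilon$.

Translating $\tau$ by $-r\omega$ with $r>0$ preserves the $\kappa_p$ and multiplies $\Omega_k$ by $e^{-rk}$. So we may also assume that $\varrho(\tau,1)<2\pi\epsilon$ on the subset. Since the $a_j$ are local coordinates, we can choose $\tau$ in it so that $(x,0)$ is generic.

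For $\nu=\pm it$ and $t\to+\infty$, Stirling's formula gives $|\gamma_p|\asymp e^{-\pi\eta_pt}$. Now use the identity $g(e_a)=e^{\nu\tau}\bar L^{-1}Y_{e_a}$, the bound (4.5), and Proposition 6.1(1). They give
$$\big|\,e_a|_p(e^{\mp2\pi t})\big|\le C\exp\Big(t\big(\pm\operatorname{Im}a\mp\operatorname{Im}\tau|_p+\pi\eta_p+2\pi\epsilon\big)\Big).$$
Put $h=\operatorname{Im}a/2\pi$. Every power $q^k$ occurring in $e_a|_p$ then satisfies
$$\kappa_p-h-\epsilon\le k\le\kappa_p-h+\eta_p+\epsilon.\tag{7.1}$$

If $h$ were at distance greater than $\epsilon$ from $\mathcal H$, this would give $e_a\in V(h)=0$. So there is a unique $h(a)\in\mathcal H$ within $\epsilon$ of $h$. By the gap condition, the integers satisfying (7.1) lie in $I_p(h(a))$. Hence $e_a$ is a multiple of $[W_{h(a)}]$. Both classes have self-pairing $1$, so
$$e_a=\pm[W_{h(a)}].$$

Both families are bases of $V$, so $a\mapsto h(a)$ is a bijection. It preserves order, again by the gap condition. Lemma 7.1 now shows that $(x,0)$ is good. ∎

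## 8. The non-equivariant limit

We now prove (C) and (D). Fix a semisimple $\tau\in B$ and an admissible phase $\theta$. The asymptotics (1.1) hold near $\tau$, and the $u_j$ are local coordinates. We may therefore move $\tau$ slightly and assume that the numbers $\operatorname{Im}(u_je^{-i\theta})$ are distinct. From now on $\tau$ is fixed.

For $|\lambda|\le r$ with $r$ small, the eigenvalues $U_j(\lambda)$ are distinct, and the frame $\Psi(\lambda)$ of normalized idempotents is holomorphic. Let $u_j(\lambda)=U_j(\lambda)+\lambda\ell_j(\lambda)$ as in Section 5. By (5.2) we have $u_j'=\ell_j$, and so
$$\partial_t\big(t\,u_j(\nu/t)\big)=U_j(\nu/t).$$
Put $t=1/z$ and regard $\nu\in\mathbb C$ as a parameter, so that $\lambda=\nu/t$. The second equation of (4.2) becomes
$$\partial_tY=\big(-U(\nu/t)+\mu/t\big)Y.\tag{8.1}$$
At $\nu=0$ this is the ordinary quantum differential equation.

**Step 1: Stokes solutions, uniformly in $\nu$.** Homogeneity of the Poincaré pairing shows that $\Psi^{-1}(\mu+\lambda\partial_\lambda)\Psi$ is skew-symmetric. Hence a gauge transformation $\Psi(\lambda)(1+P(\lambda)/t)$ brings (8.1) to the form
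$$\partial_tZ=\big(-\operatorname{diag}U_k(\nu/t)+t^{-2}G\big)Z.$$
Here $G=G(\lambda,1/t)$ is holomorphic and bounded for $|\lambda|\le r$ and large $|t|$.

Fix $j$. For each $k\ne j$, admissibility allows us to choose a unit complex number $\xi_k$ with
$$\operatorname{Re}(\xi_ke^{i\theta})>0,\qquad\operatorname{Re}\big((U_k(0)-U_j(0))\xi_k\big)<0.$$
Put $\xi_j=e^{-i\theta}$. For small $r$ and $\delta>0$, these inequalities persist for $|\lambda|\le r$ and for phases $\theta'$ with $|\theta'-\theta|\le\delta$.

Write $Z=e^{-tu_j(\nu/t)}v$, and work on the domain
$$\operatorname{Re}(te^{i\theta'})>R+|\nu|/r.\tag{8.2}$$
There we solve the integral equations
$$v_k(t)=\delta_{jk}-\int_t^{t+\infty\xi_k}\exp\Big(\int_t^{t'}(U_k-U_j)(\nu/s)\,ds\Big)\,\frac{(Gv)_k(t')}{t'^2}\,dt'.$$
The rays of integration stay in (8.2), and the exponentials have modulus at most $1$. The integral is therefore bounded by $C\sup\|v\|/\operatorname{Re}(te^{i\theta'})$, with $C$ independent of $\nu$. For large $R$ this is a contraction. We obtain a solution of (8.1), holomorphic in $(\nu,t)$, such that
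$$y_j(\nu,t)=e^{-tu_j(\nu/t)}\Big(\Psi_j(\nu/t)+O\big(1/\operatorname{Re}(te^{i\theta'})\big)\Big)\tag{8.3}$$
uniformly on (8.2).

For fixed $\nu$, the solutions $y_1,\dots,y_N$ form a basis, and $y_k$ dominates $y_j$ exponentially in the direction $\xi_k$. So $y_j$ is the only solution asymptotic to
$$e^{-tu_j(0)-\nu\ell_j(0)}\Psi_j(0)$$
in all the directions $\xi_k$. In particular it does not depend on $\theta'$. It follows that the $y_j(0,t)$ form the Stokes basis (1.1).

**Step 2: periodicity.** Write
$$y_j(\nu,t)=Y(\tau,\nu/t,1/t)\,c_j(\nu),$$
using the branch of $\arg z$ centred at $\theta$. By Corollary 4.3, $c_j$ is an entire function. By (4.4),
$$S(\tau,\nu/t,1/t)\,y_j(\nu+1,t)=Y(\tau,\nu/t,1/t)\,c_j(\nu+1).$$
Since $S_0\Psi_j=e^{\ell_j}\Psi_j$, the left side has the same leading asymptotics as $y_j(\nu,t)$ when $t\to\infty$. The uniqueness in Step 1 gives $c_j(\nu+1)=c_j(\nu)$.

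**Step 3: comparison with the difference equation.** Choose $\lambda$ with $\arg\lambda=\theta$ and $0<|\lambda|<r\sin(\delta/2)$. The eigenvalues of $A_0$ are $e^{-a_j}$ with $a_j=u_j(\lambda)/\lambda$. Avoiding countably many values of $\lambda$, we may assume that $x=(\tau,\log\lambda)$ is regular.

Put $t=\nu/\lambda$, where $|\arg\nu|\le\pi/2+\delta/2$. We can choose $\theta'$ so that $\operatorname{Re}(te^{i\theta'})\ge|t|\sin(\delta/2)$. Then (8.2) holds for large $|\nu|$, and (8.3) gives
$$Y(\nu)\,c_j(\nu)=e^{-a_j\nu}\big(\Psi_j(\lambda)+O(\nu^{-1})\big).$$
By (4.6), the entire periodic function $c_j$ is a Laurent polynomial in $q$. It thus defines a class $\widetilde E_j\in V$.

Choose a generic pair $(x,\theta_1)$ with $|\theta_1|<\delta/2$. Parts (1) and (2) of Proposition 6.1 give $\widetilde E_j=\pm e_{a_j}$. By Proposition 7.2, $\widetilde E_j$ is the class of an equivariant complex $\mathcal E_j$, and the objects $q^k\otimes\mathcal E_j$ form a full exceptional collection in $D^b([X/T])$. They generate the objects $W_h$, and hence they generate $D^b(X)$.

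**Step 4: specialization.** Let $E_j\in K(X)$ be the class underlying $\mathcal E_j$. Setting $\nu=0$ in Step 2 gives
$$y_j(0,t)=Y_{\widetilde E_j}(\tau,0,z)=\mathcal Z(E_j).$$
The Stokes matrix is the matrix of pairings $(y_j(e^{-\pi i}z),y_k(z))$. It is unitriangular when the $u_j$ are ordered by decreasing $\operatorname{Im}(u_je^{-i\theta})$ [GGI, §2.6]. By (4.3) it equals $\chi(E_j,E_k)$.

The lattice $K(X)$ has rank $N$, its Euler form is integral, and this Gram matrix has determinant $1$. Therefore the $E_j$ form a $\mathbb Z$-basis. This proves (C) and (D), and completes the proof of the Main Theorem. ∎
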